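# Homotopy exponents of SU(n) and cyclotomic transfers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p$ be an odd prime and $n\ge2$. The $v_1$-periodic homotopy groups of $\mathrm{SU}(n)$ are governed by cyclotomic $\psi$-coefficients, and Davis conjectured that they account for the homotopy $p$-exponent of $\mathrm{SU}(n)$. We show that $\pi_*(\mathrm{SU}(n))$ contains elements of order $p^{\,n-1+\mathrm{ord}_p((n-1)!)}$. This disproves the conjecture at every odd prime, by a margin linear in $n$. It also determines the exponent of $\mathrm{SU}(n)$ for $n<p^2+p$, and the method settles thirteen open cases for exceptional Lie groups. The new elements are $v_2$-periodic and are built from the cyclotomic extensions of the $T(2)$-local sphere.

## 1. Introduction

Throughout, $p$ is an odd prime, spaces and spectra are localized at $p$, and topological $K$-theory has $p$-adic coefficients. The *homotopy $p$-exponent* $\exp_p(X)$ is the largest $e$ such that some $\pi_i(X)$ has an element of order $p^e$. By the work of Cohen, Moore and Neisendorfer [CMN, N], $\exp_p(S^{2n+1})=n$. For $k\ge n\ge2$ put
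$$e_p(n,k)=\min_{m\ge n}\mathrm{ord}_p(m!\,S(k,m)),\qquad \bar e_p(n)=\max_k e_p(n,k),$$
where $S(k,m)$ is a Stirling number of the second kind.

Part (i) of the following result is due to Davis [D] and Davis and Sun [DS], and part (ii) to Davis and Theriault [DT].

**Theorem 1.0.** (i) *We have $v_1^{-1}\pi_{2k}(\mathrm{SU}(n))\cong\mathbb Z/p^{e_p(n,k)}$. The $v_1$-periodic $p$-exponent of $\mathrm{SU}(n)$ is $\bar e_p(n)$, and*
$$\exp_p(\mathrm{SU}(n))\ge\bar e_p(n)\ge n-1+\mathrm{ord}_p(\lfloor n/p\rfloor!).$$
(ii) *If $n<p^2+p$, then $\exp_p(\mathrm{SU}(n))\le n-1+\mathrm{ord}_p((n-1)!)$.*

The lower bound rests on the divisibility of sums $\sum_{k\equiv r\ (\mathrm{mod}\ p)}(-1)^k\binom nk f((k-r)/p)$. For $f(x)=\binom xl$ these are the cyclotomic $\psi$-coefficients of Wan [W] and Sun and Wan [SW]. They describe the left inverse $\psi$ of the Frobenius $\varphi(T)=(1+T)^p-1$ on $A=\mathbb Z_p[[T]]$.

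Davis and Sun singled out as the main open question whether $\bar e_p(n)$ agrees, or almost agrees, with the actual exponent.

**Conjecture** (Davis; see [DS, Section 2])**.** *For every odd prime $p$, $\exp_p(\mathrm{SU}(n))=\bar e_p(n)$.*

Our main result gives a negative answer to both forms of the question.

**Theorem 1.1.** *For every $n\ge2$, infinitely many of the groups $\pi_i(\mathrm{SU}(n))$ contain an element of order*
$$p^{\,n-1+\mathrm{ord}_p((n-1)!)}.$$

**Corollary 1.2.** (i) *If $n<p^2+p$, then $\exp_p(\mathrm{SU}(n))=n-1+\mathrm{ord}_p((n-1)!)$.*

(ii) *The Conjecture fails for $n=p+2$ and for all large $n$. For fixed $p$,*
$$\exp_p(\mathrm{SU}(n))-\bar e_p(n)\ge\frac n{2p-1}-O(\log n).$$

*Remark* 1.1. For $n>p$, exact values were obtained in [DT] only when $n=p+1$ or $2p$. As an example of the gap, $\bar e_3(41)=45$ by [DS], whereas $\exp_3(\mathrm{SU}(41))\ge58$. For $n\ge p^2+p$ we prove only the lower bound.

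The number in Theorem 1.1 is the order of $T$ in $TA/(T^nA+\varphi(TA))$, and the theorem is a special case of the next one. Let $Q(X)$ be the quotient of $K^{-1}(X)$ by the decomposable elements. It carries the operation $\theta=\psi^p/p$, where $\psi^p$ is the Adams operation on $\widetilde K^0(\Sigma X)$.

**Theorem 1.3.** *Let $X$ be a retract of a complex Stiefel manifold $U(n)/U(l)$, where $1\le l<n$. If $Q(X)/\theta Q(X)$ has an element of order $p^e$, then so do infinitely many of the groups $\pi_i(X)$.*

**Corollary 1.4.** *We have $\exp_p(F_4)=\exp_p(E_6)=12$ for $p=5,7$. For $p=5,7,11,13$ we have $\exp_p(E_7)=20,19,18,18$ respectively. For $11\le p\le23$ we have $\exp_p(E_8)=30$.*

*Remark* 1.2. By Bousfield [B], the $v_1$-periodic groups of $\mathrm{SU}(n)$ are dual to the kernels and cokernels of the operators $\psi^r-r^k$ on $Q/\theta Q$, where $r$ topologically generates $\mathbb Z_p^\times$. Theorem 1.3 says that the actual homotopy groups attain the exponent of the whole module.

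We now describe the source of the new elements. Let $L$ denote $T(2)$-localization, with unit $\mathbb S$ and smash product $\otimes$, and write $\mathbb S[Z]=L\Sigma^\infty_+Z$. Let $E$ be Morava $E$-theory of height 2, with $\pi_0E=\mathbb Z_p[[u]]$. Carmeli, Schlank and Yanovski [CSY2] constructed a tower of faithful $(\mathbb Z/p^i)^\times$-Galois extensions $\mathbb S[\omega_{p^i}]$ of $\mathbb S$, with
$$\mathbb S[B^2C_{p^j}]\simeq\prod_{i=0}^j\mathbb S[\omega_{p^i}].\tag{1.1}$$

Put $R_k=\mathbb S[\omega_{p^{k+1}}]^{h\mathbb F_p^\times}$ for $k\ge1$. We identify its Galois group with the subgroup $C_{p^k}$ of the circle group $\mathbb T$ by $1+p\mapsto e^{2\pi i/p^k}$. Define the *cyclotomic transfer*
$$\tau_k:\ \Sigma\,\mathbb S[B\mathbb T]\xrightarrow{\ \mathrm{norm}\ }\mathbb S^{h\mathbb T}\longrightarrow R_k^{hC_{p^k}}\simeq\mathbb S .$$

**Theorem 1.5.** *Let $Y$ be a compact $T(2)$-local spectrum, and let $z\in\pi_*(Y\otimes\mathbb S[B\mathbb T])$ have nonzero Hurewicz image in $E$-homology. Then $\tau_k(z)\in\pi_{*+1}(Y)$ is nonzero for all large $k$.*

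*Remark* 1.3. The proof uses the mechanism by which Burklund, Hahn, Levy and Schlank [BHLS] disproved the telescope conjecture: cyclotomic redshift, asymptotic constancy, and loops of nonzero degree in a circle. They also announced, with Carmeli and Yanovski, that some telescopic homotopy groups are not finitely generated. Theorem 1.5 supplies explicit classes whose orders can be controlled.

Theorem 1.5 is proved in Section 2. In Section 3 we show that certain cyclotomic transfers are $v_1$-power torsion, which is what allows us to return to ordinary homotopy groups. Section 4 contains the proof of Theorem 1.3, and the remaining results are deduced in Section 5.

## 2. Proof of Theorem 1.5

Let $\ell$ be the $p$-complete connective Adams summand. Let $\mathbb Z$ act on $\ell$ by $\psi^{1+p}$, and put $J_k=\ell^{hp^k\mathbb Z}$, which has a residual action of $C_{p^k}$. We use the following three known results.

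**(a)** ([HW], [HRW, Sections 4 and 6].) Fix an $E_\infty$-orientation $MU\to\ell$. Let $\mathcal C^\bullet$, $\mathcal N^\bullet$, $\mathcal T^\bullet$ be the homotopy rings of the $p$-complete $\mathrm{THH}$, $\mathrm{TC}^-$, $\mathrm{TP}$ of $\ell$ relative to $MU^{\wedge(\bullet+1)}$. They are even, and $(p,v_1)$ is a regular sequence on them. A bar denotes reduction modulo $(p,v_1)$.

The rings $\mathcal N^\bullet$ and $\mathcal T^\bullet$ are complete for the filtration by powers of the orientation class $t$, with associated graded rings $\mathcal C^\bullet[t]$ and $\mathcal C^\bullet[t^{\pm1}]$. The ring $\bar{\mathcal C}^0$ is polynomial, each $\bar{\mathcal C}^i$ is flat over it, and
$$H^*(\bar{\mathcal C}^\bullet)=\mathbb F_p[\mu]\otimes\Lambda(\lambda_1,\lambda_2),\qquad \mu\in H^0,\quad|\mu|=2p^2,\quad\lambda_1,\lambda_2\in H^1.\tag{2.1}$$
The leading term of $v_2$ is $t\mu$.

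The groups $H^*(\bar{\mathcal N}^\bullet)$ and $H^*(\bar{\mathcal T}^\bullet)$ are the $E_2$-terms of descent spectral sequences for $V(1)_*\mathrm{TC}^-(\ell)$ and $V(1)_*\mathrm{TP}(\ell)$. The cyclotomic Frobenius induces a $v_2$-linear map between them, and it is an isomorphism on the abutments in large degrees.

**(b)** ([BHLS, Theorem C], applicable to $\ell$ by [HW].) If $V$ is a finite spectrum of type 3, then for large $k$ the spectrum $V\wedge\mathrm{TC}(J_k)$ is bounded and independent of $k$.

**(c)** There is a unital $C_{p^k}$-equivariant map $R_k\to L\,\mathrm{TC}(J_k)$. Indeed, $L_{K(1)}J_k$ is the height one analogue of $R_k$. Cyclotomic redshift [BCSY, Theorem 4.11] therefore gives a map from $R_k$ to $LK(L_{K(1)}J_k)$. This is $LK(J_k)$ by purity [LMMT], and we compose with the cyclotomic trace.

For $p\ge5$, the first assertion of the next lemma also reflects the calculation of Ausoni and Rognes [AR].

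**Lemma 2.1.** *We have $H^0(\bar{\mathcal T}^\bullet)=\mathbb F_p[v_2]$. Over $\bar{\mathcal N}^0$, the series $[p](x)$ is $v_2x^{p^2}$ times an invertible power series.*

*Proof.* All elements are taken to be homogeneous. By (2.1), a nonzero $w\in H^0(\bar{\mathcal T}^\bullet)$ has leading term $\mu^it^s$, up to a scalar.

The associated graded ring of $\bar{\mathcal T}^\bullet/v_2$ is $(\bar{\mathcal C}^\bullet/\mu)[t^{\pm1}]$, and $H^0(\bar{\mathcal C}^\bullet/\mu)=\mathbb F_p$. So a nonzero class in $H^0(\bar{\mathcal T}^\bullet/v_2)$ of degree $-2s'$ has filtration exactly $s'$. Hence $v_2$ divides $w$ whenever $i>0$. Thus $w$ is $v_2^i$ times an invariant unit with leading term $t^{s-i}$.

The exponents of $t$ which occur in invariant units form a group $h\mathbb Z$. Suppose that $h>0$. Then $H^0(\bar{\mathcal T}^\bullet)/v_2$ is nonzero in every degree divisible by $2h$.

On the other hand, $H^0(\bar{\mathcal N}^\bullet)$ consists of the $w$ with $s\ge0$. Let such a $w$ have positive degree. If $s>0$, then $w\in v_2H^0(\bar{\mathcal N}^\bullet)$. If $s=0$, then $h\mid i$. So in positive degrees, $H^0(\bar{\mathcal N}^\bullet)/v_2$ lives only in multiples of $2hp^2$.

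Both spectral sequences in (a) are concentrated in cohomological degrees $0,1,2$ and in even internal degrees, so they collapse. Hence the Frobenius $H^0(\bar{\mathcal N}^\bullet)\to H^0(\bar{\mathcal T}^\bullet)$ is onto in large degrees. This is a contradiction. Therefore $h=0$, so $s=i$ for every $w$, and the first assertion follows.

The associated graded ring of $\bar{\mathcal N}^\bullet/v_2$ is $\bar{\mathcal C}^\bullet[t]/(t\mu)$. So $H^0(\bar{\mathcal N}^\bullet/v_2)$ has no nonzero class of positive degree and positive filtration. Applying this to $v_3,v_4,\ldots$ in turn shows that they are all divisible by $v_2$. This gives the second assertion. ∎

Let $\chi$ be the standard character of $\mathbb T$.

**Lemma 2.2.** *Let $Y=F\wedge V$, where $F$ is a finite spectrum with even cells and $V$ is a generalized Moore spectrum with $MU_*V=MU_*/(p^a,v_1^b)$. Let $z\in\pi_{d-1}(Y\wedge\mathbb{CP}^{m-1}_+)$ be nonzero in $MU$-homology. Let $x\in\pi_d(Y^{h\mathbb T})$ be its norm, and let $x_j$ be the pullback of $x$ along the $p^j$-th power map of $\mathbb T$. Then $x_j$ has nonzero image in $\pi_d(Y\wedge\mathrm{TC}^-(\ell))$ for all but finitely many $j$.*

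*Proof.* The comodule $M=MU_*Y$ has a finite filtration whose quotients are shifts of $MU_*/(p,v_1)$. The sequence $(p,v_1,v_2)$ is regular on $\mathcal N^\bullet$. So the filtration stays exact after tensoring with $\mathcal N^\bullet$ over $MU_*$, and $M\otimes\mathcal N^\bullet$ has no $v_2$-torsion. This module is the $Y$-homology of relative $\mathrm{TC}^-$. By Lemma 2.1, the elements $t$ and $t_j=[p^j](t)$ act invertibly on $M\otimes\mathcal N^\bullet[v_2^{-1}]$, and
$$H^0(M\otimes\mathcal N^\bullet[v_2^{-1}])\ \text{ is finite in each degree.}\tag{2.2}$$

Regard $z$ as an element of $\pi_d(Y\wedge S(m\chi)_+)^{h\mathbb T}$. Then $x$ is its image under the first map of the cofibration $S(m\chi)_+\to S^0\to S^{m\chi}$. The Hurewicz image of $z$ is the boundary of a nonzero principal part
$$z(t)=\sum_{i=1}^mz_it^{-i}\ \in\ t^{-m}M[[t]]=\pi_*(MU\wedge Y\wedge S^{m\chi})^{h\mathbb T}.$$

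Suppose that the image of $x_j$ vanishes. Then the pullback of $z$ becomes the boundary of a class
$$w_j\in\pi_{d+1}\big(Y\wedge S^{m\chi^{p^j}}\wedge\mathrm{THH}(\ell)\big)^{h\mathbb T}.$$
The image of $w_j$ lies in the group (2.2) and is congruent to $z(t_j)$ modulo $M\otimes\mathcal N^0$. It therefore suffices to show that no residue class modulo $M\otimes\mathcal N^0$ contains $z(t_j)$ for infinitely many $j$.

Let $M'$ be the first stage of the filtration containing all the $z_i$. Since $(M/M')\otimes\mathcal N^0$ has no $v_2$-torsion, we may replace $M$ by $M'$. Project to the top quotient of $M'$, and let $\bar z_i$ be the nonzero coefficient with $i$ largest. As $z$ is primitive, so is $\bar z_i\in MU_*/(p,v_1)$. Hence $\bar z_i$ is a nonzero scalar times some $v_2^c$.

The projection of $z(t_j)$ to $\bar{\mathcal N}^0[v_2^{-1}]$ thus has $t$-adic order $c-i\,\mathrm{ord}_t(t_j)$ for large $j$. This tends to $-\infty$, which proves the claim. ∎

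*Proof of Theorem 1.5.* The module $E_*/(p^\infty,u^\infty)$ is the injective hull of the residue field. So for a suitable generalized Moore spectrum $V$, and after a shift of degrees, there is a map $Y\to E\wedge V$ under which $z$ remains nonzero. Every map from a finite spectrum to $E$ factors through a finite spectrum with even cells [HoS, Section 2]. By compactness we may therefore replace $Y$ by $L(F\wedge V)$, with $F$ as in Lemma 2.2. From now on $Y$ denotes $F\wedge V$, and $v$ is a $v_2$-self map of it.

By (b) applied to $Y/v$, there is a $d_0$ such that for all large $k$ the fiber of
$$Y\wedge\mathrm{TC}(J_k)\longrightarrow Y\wedge L\,\mathrm{TC}(J_k)\tag{2.3}$$
has no homotopy above degree $d_0$. The same then holds after taking homotopy fixed points.

Multiplying $z$ by a power of $v$, we may assume that $z\in\pi_{d-1}(Y\wedge\mathbb{CP}^{m-1}_+)$ with $d>d_0$. By Lemma 2.2 we can fix $j$ such that $x_j$ is nonzero in $\pi_d(Y\wedge\mathrm{TC}^-(\ell))$.

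Next we pass to a finite quotient of $\ell$. Put
$$\ell_s=\tau_{\le s}\big(\ell\wedge\mathrm{Tot}_s(H\mathbb F_p^{\wedge(\bullet+1)})\big).$$
These are $E_\infty$-rings with finite total homotopy. The map $\ell\to\{\ell_s\}$ is a pro-isomorphism on each mod $p$ homology group, and hence so is the induced map on $\mathrm{THH}$. Thus
$$Y\wedge\mathrm{TC}^-(\ell)\simeq\lim_{s,r}\big(\tau_{\le s}(Y\wedge\mathrm{THH}(\ell_s))\big)^{hC_{p^r}}.$$
The terms have finite homotopy groups, so there is no $\lim^1$. Hence for some $s$,
$$x_j\ne0\ \text{ in }\ \pi_d(Y\wedge\mathrm{THH}(\ell_s))^{hC_{p^r}}\quad\text{for all large }r.\tag{2.4}$$

Since $\ell$ has finite type mod $p$, there are only finitely many homotopy classes of $E_\infty$-maps $\ell\to\ell_s$. The Adams operations in $1+p\mathbb Z_p$ permute them, and stabilizers have $p$-power index. So for some $k_0$ the map $\ell\to\ell_s$ is $p^{k_0}\mathbb Z$-equivariant, with trivial action on $\ell_s$.

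For $k\ge k_0$ we obtain a ring map $J_k\to\ell_s^{\,O}$, where $O=B(p^k\mathbb Z)$ is a circle. It is equivariant for $C=C_{p^{k-k_0}}$, which acts on $O$ by rotations. It induces unital $(\mathbb T\times C)$-equivariant maps
$$\mathrm{THH}(J_k)\to\mathrm{THH}(\ell_s^{\,O})\to\mathrm{THH}(\ell_s)^{\mathrm{Map}(\mathbb T,O)}.$$

The geodesic loops of degree $\pm p^j$, for the appropriate sign, form a single orbit of $\mathbb T\times C$. Its stabilizer is $C_{p^{j+k-k_0}}\subset\mathbb T$, mapping to $C$ by the $p^j$-th power. Restricting to this orbit gives a map
$$(Y\wedge\mathrm{TC}(J_k))^{hC_{p^k}}\longrightarrow(Y\wedge\mathrm{THH}(\ell_s))^{hC_{p^{j+k-k_0}}}$$
which takes the image of $x$ to the image of $x_j$.

By (2.4), $x$ is nonzero in the source for large $k$. By (2.3) it is nonzero in $\pi_d(Y\wedge L\,\mathrm{TC}(J_k))^{hC_{p^k}}$. By (c) it is then nonzero in $\pi_d(Y\wedge R_k)^{hC_{p^k}}=\pi_d(LY)$, where it equals $\tau_k(z)$. ∎

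## 3. A torsion property of cyclotomic transfers

Fix $a\ge2$. Let $\mathbb M$ be the mod $p^a$ Moore ring spectrum, and let $\alpha\in\pi_*\mathbb M$ realize a positive power of $v_1$.

By [CSY1], homotopy orbits and fixed points of finite groups agree $T(2)$-locally. Moreover, a $\pi$-finite space $B$ has a cardinality $|B|\in\pi_0\mathbb S$, and $\mathbb S[B]$ is self-dual. From the duality data, the trace of a self-map of $B$ is the cardinality of its homotopy fixed point space. The same formula holds in families.

Let $C=C_{p^j}$ and $\Xi=\mathrm{Hom}(C\times C,C)$. For $\xi\in\Xi$, let $C_\xi$ be the set $C$ with $C\times C$ acting through $\xi$. Let $d(\xi)\in\pi_0\mathbb S^{B(C\times C)}$ be the dimension of the local system $\mathbb S[C_\xi]$. The next proof uses symmetric group idempotents in the manner of J. H. Smith and Deligne.

**Lemma 3.1.** *Let $\mathfrak p$ be a ring homomorphism from $\pi_0\mathbb S^{B(C\times C)}$ to a domain of characteristic zero. Then $\Xi_0=\{\xi:\mathfrak p(d(\xi))\ne0\}$ is a subgroup of $\Xi$, and*
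$$p^{-j}\cdot\#\Xi_0\cdot\mathfrak p(|BC|)\in\mathbb Z.$$

*Proof.* We have $d(0)=p^j$ and $C_\xi\times C_{\xi'}\cong C_\xi\times C_{\xi'-\xi}$. Hence $\mathfrak p(d(\xi))\in\{0,p^j\}$, and $\Xi_0$ is a subgroup.

The group $\Xi=[B(C\times C),BC]$ acts up to homotopy on the constant local system $\mathbb S[BC]$ by fiberwise translation. The fixed point family of $\xi$ is $BC\times C_\xi$, so its trace is $|BC|\,d(\xi)$. In the rationalized homotopy category, the averaging idempotent $\varepsilon$ of $\Xi$ therefore has a trace $\delta$ with
$$\mathfrak p(\delta)=p^{-j}\cdot\#\Xi_0\cdot\mathfrak p(|BC|).$$

Choose $m>p^{2j}$ and consider the partition $\nu=((p-1)m,\ldots,2(p-1),p-1)$, of size $N$ say. It is a $p$-core, so its central idempotent $e_\nu$ lies in $\mathbb Z_{(p)}[\Sigma_N]$. The completed $E$-homology of $BC$ is even and free of rank $p^{2j}<m$. So the summand $e_\nu\mathbb S[BC]^{\otimes N}$ is $K(2)$-acyclic. It is also dualizable, and hence it is zero by the nilpotence theorem [HS].

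The trace of $e_\nu\varepsilon^{\otimes N}$ is thus zero. By the hook content formula, this trace is a nonzero rational multiple of $\prod_{(r,s)\in\nu}(\delta+s-r)$. Therefore $\mathfrak p(\delta)\in\mathbb Z$. ∎

**Lemma 3.2.** *Let $\{P_N\}$ be a tower of dualizable $T(2)$-local spectra such that $\{R_k\otimes P_N\}$ is pro-zero. Then every element of $\operatorname{colim}_N[P_N,\mathbb S\wedge\mathbb M]_*$ is killed by a power of $\alpha$.*

*Proof.* Let $\mathcal D$ be the category of dualizable $T(2)$-local spectra. Let $U\in\mathrm{Ind}(\mathcal D)$ be the finite localization of the unit away from $R_k$. Thus $U$ is a commutative algebra, $R_k\otimes U=0$, and every object annihilated by $R_k$ is a $U$-module. In particular $\operatorname{colim}P_N^\vee$ is a $U$-module. It suffices to show that the $E_\infty$-ring $\Gamma U=\mathrm{map}(\mathbb S,U)$ is $K(1)$-acyclic.

Suppose not. Then $B=L_{K(1)}(KU\wedge\Gamma U)$ is nonzero, and $\pi_0B$ is a $\delta$-ring in which $p$ is not invertible. So $\pi_0B$ maps to the Witt ring $W(\kappa)$ of a perfect field $\kappa$ of characteristic $p$.

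For a $T(2)$-local spectrum $P$ with $C_{p^j}$-action, put
$$\mathrm{tw}_j(P)=(R_j\otimes P)^{hC_{p^j}}.$$
By Galois descent this functor is symmetric monoidal, and $R_j\otimes\mathrm{tw}_j(P)\simeq R_j\otimes P$. Take $j=2k$ and define
$$\mathfrak p:\ \pi_0\mathbb S^{B(C\times C)}\to\pi_0\mathbb S^{BC}\to B^0(BC)=\pi_0B\otimes R(C)\to W(\kappa)[\zeta_{p^j}].$$
The first map applies $\mathrm{tw}_j$ to the second factor, and the last evaluates characters at a generator of $C$.

Write $\xi=(\xi_1,\xi_2)$. If $\xi_2$ has order at least $p^k$, then the twist of $\mathbb S[C_\xi]$ is a local system on $BC$ whose fiber is an $R_k$-module. It is annihilated by $U$, so $\xi\notin\Xi_0$. If $\xi_2=0$ and $\xi_1\ne0$, then a generator of $C$ has no fixed point on $C_\xi$, and again $\xi\notin\Xi_0$. Hence $\#\Xi_0\le p^{k-1}$.

Now let $\delta_i=\mathfrak p(\dim\mathbb S[\omega_{p^i}])$, and let $\phi$ be Euler's function. The Galois property gives $\delta_i\delta_{i'}=\phi(p^i)\delta_{i'}$ for $i\le i'$. Also $\delta_0=1$, and $\delta_{k+1}=0$ because $\mathbb S[\omega_{p^{k+1}}]$ is an $R_k$-module. So there is a $k'\le k$ with $\delta_i=\phi(p^i)$ for $i\le k'$ and $\delta_i=0$ for $i>k'$. By (1.1),
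$$\mathfrak p(|B^2C|)\,\mathfrak p(|BC|)=\mathfrak p(\dim\mathbb S[B^2C])=p^{k'}.$$
Both factors lie in $W(\kappa)$, so $\mathrm{ord}_p\,\mathfrak p(|BC|)\le k$.

The integer in Lemma 3.1 therefore has $p$-adic order at most $-2k+(k-1)+k<0$. This is impossible. ∎

Let $Z_m=\mathbb{CP}^m\times BC_p$. Let $\gamma$ and $\eta$ be the standard line bundles on the two factors, and map $Z_m$ to $B\mathbb T$ by $\gamma\otimes\eta$. The norm identifies $\mathbb S^{Z_m}$ with the localization of
$$Z_m'=(\mathbb{CP}^m_+)^\vee\wedge BC_{p+}.$$
The restriction of $\tau_k$ to $Z_m$ is thus a class $\tau_k|Z_m\in\pi_1(LZ'_m)$.

**Lemma 3.3.** *Let $D$ be a $T(1)$-acyclic spectrum, and let $f:\Sigma^sZ'_m\to D\wedge\mathbb M$ be a map of spectra. Then $(Lf)_*(\tau_k|Z_m)$ is killed by a power of $\alpha$.*

*Proof.* The circle bundle $\widetilde Z$ of $\gamma\otimes\eta$ is equivalent to the lens space $S^{2m+1}/C_p$. Let $P_N$ be the localized Thom spectrum of $-N\eta$ over $\widetilde Z$. It is dualizable. It has an action of $\mathbb T$, whose homotopy orbits are the localization of $Z_m^{-N\eta}$.

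By naturality of the norm, the restriction of $\tau_k$ to $Z_m^{-N\eta}$ factors as
$$\Sigma(P_N)_{h\mathbb T}\to\mathrm{tw}_k(P_N)\to\mathrm{tw}_k(P_0)\to\mathbb S.$$
The bundle $(m+1)\eta$ has a nowhere vanishing section over $\widetilde Z$. So the underlying tower $\{P_N\}$ is pro-zero, and Lemma 3.2 applies to $\{\mathrm{tw}_k(P_N)\}$. Hence for some $c$ and $N$, the class $\alpha^c\,\tau_k|Z_m$ restricts to zero on $Z_m^{-N\eta}$.

By the cofibration $S(N\eta)_+\to S^0\to S^{N\eta}$, this class comes from $LF\wedge\mathbb M$, where
$$F=(\mathbb{CP}^m_+)^\vee\wedge(S(N\eta)/C_p)_+\subset Z'_m.$$
Since $F$ is finite and $D$ is $T(1)$-acyclic, $f|F$ is killed by a power of $\alpha$. Applying the $\mathbb M$-linear extension of $f$ completes the proof. ∎

## 4. Proof of Theorem 1.3

Let $\Phi$ be the Bousfield–Kuhn functor at height 2 (see [K]). It preserves products and fiber sequences, and $\Phi\Omega^\infty=L$. For a finite complex $V$ of type 2 we have $[V,\Phi X]_*=v_2^{-1}\pi_*(X;V)$.

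Put $\widehat E=L_{K(1)}E$. The ring $\Lambda=\pi_0\widehat E=\mathbb Z_p((u))^\wedge_p$ is a discrete valuation ring. Over $\Lambda$, the $p$-divisible group $G$ of $E$ has a connected part and an étale part, each of height one. For a spectrum $P$ and a pointed space $X$ write
$$\mathcal E(P)=L_{K(1)}L_{K(2)}(E\wedge P),\qquad\Psi(X)=\mathcal E(\Phi X).$$

Let $\partial=\operatorname{colim}_m\Sigma^{-m}\Psi(S^m)$, formed in $K(1)$-local $\widehat E$-modules. The linearization of $\Psi$ gives a natural map
$$\sigma:\Psi(X)\to\partial\wedge X$$
for $p$-locally finite $X$.

**Lemma 4.1.** *For $r\ge2$, $\Phi$ takes the diagonal $X\to X^{\wedge r}$ to a $C_r$-equivariantly null map.*

*Proof.* The map factors through $\Phi(X^r)$, which is the $C_r$-object induced from the first factor. The inclusion of that factor in $X^r$ becomes constant in $X^{\wedge r}$. ∎

We recall the results of Arone, Mahowald and Dwyer [AM, AD] on the Goodwillie tower of an odd sphere $X$. The layer $D_r(X)$ vanishes unless $r$ is a power of $p$. The layer $D_{p^2}(X)$ is $T(1)$-acyclic, and $X\to P_{p^2}(X)$ is a $\Phi$-equivalence. With $\Delta_j=(C_p)^j$, the layer $D_{p^j}(X)$ is the Steinberg summand of $\Sigma^{-j}(X^{\wedge p^j})_{h\Delta_j}$. This splitting is induced by equivariant maps of coefficient spectra, so it is natural in $X$.

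The $E$-theory of this tower was described by Behrens and Rezk [BR] and Zhu [Z]. We derive the properties that we need.

**Lemma 4.2.** *Let $i\ge1$.*

(i) *The homotopy groups of $\Psi(S^{2i+1})$ have finite length, lie in odd degrees, and are quotients of those of $\mathcal E(D_{p^2}(S^{2i+1}))$.*

(ii) *The module $\partial$ is a sum of $p-1$ copies of $\Sigma^{-1}\widehat E$. The composite of $\sigma:\Psi(S^{2i+1})\to\Sigma^{2i+1}\partial$ with the projection to any one of them has order at least $p^i$.*

*Proof.* Let $\bar\rho_j$ be the reduced real regular representation of $\Delta_j$. It admits a complex structure, since $p$ is odd. So applying $\mathcal E$ to the three layers of $\Sigma^{-2i-1}P_{p^2}(S^{2i+1})$ gives, for each $i\ge0$, a complex of finite free $\Lambda$-modules
$$\Lambda=F^0(i)\to F^1(i)\to F^2(i).$$
Suspension gives maps of complexes $F^\bullet(0)\to F^\bullet(i)$. Under the Thom isomorphism these are multiplication by $\epsilon_j^{\,i}$ on $F^j$, where $\epsilon_j$ is the Euler class of $\bar\rho_j\otimes\mathbb C$.

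The module $F^1$ is an $\mathbb F_p^\times$-eigenspace in an equivariant line bundle on $G[p]$. The class $\epsilon_1$ is topologically nilpotent on the identity component and invertible on its complement. The complement has rank $p^2-p$, and $\mathbb F_p^\times$ acts freely on it. So the summand $F^1_u$ on which $\epsilon_1$ is invertible has rank $p$.

We claim that $\epsilon_2$ acts on $F^2$ as $p$ times a unit. This may be checked over an algebraically closed field of characteristic zero, using character theory [HKR]. There the Thom module is a sum of lines indexed by pairs of points of $G[p]$.

The zero pair contributes nothing to the Steinberg summand. For a pair of rank one, the stabilizer $\mathbb F_p\rtimes\mathbb F_p^\times$ acts on the line by the orientation character of the fixed part of $\bar\rho_2$, which is the Legendre symbol. The Steinberg module restricts to the permutation module on $\mathbb F_p$, which does not contain this character. So only bases of $G[p]$ contribute. On bases, $\epsilon_2$ is the product of the coordinates of all nonzero points of $G[p]$, and this is $p$ times a unit. The claim follows.

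Next, the map $F^0(i)\to F^1(i)$ is nonzero mod $p$ for $i\ge1$. Otherwise, with $X=S^{2i+1}$, the stabilization $\Psi(X)/p\to\widehat E\wedge X/p$ would be onto on homotopy groups, since parity allows no further differential. By Lemma 4.1, the diagonal $\widehat E\wedge X\to\mathcal E((L\Sigma^\infty X^{\wedge p})^{hC_p})$ would then vanish on mod $p$ homotopy. But it takes a generator to the Euler class of $(2i+1)\bar\rho_1$, which is invertible off the identity component of $G[p]$.

Thus $F^1(i)/F^0(i)$ is free. The cohomology of $F^\bullet(i)$ is torsion for $i\ge1$, because a power of $p$ annihilates $\Phi S^{2i+1}$ [CMN, N]. So this cohomology is concentrated at $F^2(i)$, which proves (i).

In the $p$-completed colimit over $i$, the module $F^2$ disappears and $F^1$ becomes $F^1_u$. Hence $\partial$ is free on $F^1_u/F^0$, which has rank $p-1$ and lies in odd degrees. The map $\sigma$ is the $\mathrm{Ext}^1$-class represented by the natural surjection $F^1(i)/F^0(i)\to F^1_u/F^0$.

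Let $q:F^1(i)/F^0(i)\to\Lambda$ be one of its components. If $p^c$ kills the class of $q$, then $p^cq$ extends over $F^2(i)$. Now $q$ maps the image of $F^1(0)$ onto $\Lambda$, while the differential takes that image into $p^iF^2(i)$. So $c\ge i$. ∎

Put $E'=L_{K(1)}(\widehat E\wedge KU)$. The ring $\Lambda'=\pi_0E'$ is faithfully flat over $\Lambda$, and over it the connected part of $G$ is identified with $\mu_{p^\infty}$.

**Lemma 4.3.** *For $X$ and $e$ as in Theorem 1.3, $\pi_*\Psi(X)$ is a finitely generated torsion module over $\pi_*\widehat E$ with an element of order $p^e$.*

*Proof.* Fix a projection $\partial\to\Sigma^{-1}\widehat E$. For any $p$-locally finite $X$ with torsion-free $K$-theory, composition with $\sigma$ gives a natural homomorphism
$$\sigma^*:K^{-1}(X)\to\mathcal H(X):=\pi_*\mathrm{Hom}_{\widehat E}(\Psi(X),E').$$
By Lemma 4.1 with $r=2$, it kills decomposable elements.

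It also kills $\theta y$ for every $y\in K^{-1}(X)=\widetilde K^0(\Sigma X)$. To see this, take the total $p$-th power of $y$ in $\widetilde K^0_{C_p}(S^p\wedge X^{\wedge p})$ and pull it back along the diagonal of $X$. By the Thom isomorphism we obtain a class $w\in K^{-1}(X)\otimes R(C_p)$. By Lemma 4.1 with $r=p$, $\sigma^*$ kills the image of $w$ under every linear form $R(C_p)\to\mathbb Z_p$.

Restrict further along $S^1\subset S^p$, and evaluate at a generator $g$ of $C_p$. This gives
$$w(g)\prod_{s=1}^{(p-1)/2}(1-\zeta_p^s)=\psi^py=p\,\theta y.$$
So $w(g)$ is $\theta y$ times an element of $\mathbb Z_p[\zeta_p]$ which is not divisible by $p$. A suitable linear form therefore takes $w$ to $\theta y$.

We thus have a natural map $Q(X)/\theta Q(X)\to\mathcal H(X)$. For $X=S^{2i+1}$ its source is $\mathbb Z/p^i$, and it is injective by Lemma 4.2(ii) and faithful flatness.

Now consider the fibrations
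$$U(n-1)/U(l)\to U(n)/U(l)\to S^{2n-1}.\tag{4.1}$$
They give short exact sequences on $Q$. Since $\theta$ is injective, they also give short exact sequences on $Q/\theta Q$. By Lemma 4.2(i) they give short exact sequences on $\pi_*\Psi$, and hence on $\mathcal H=\mathrm{Ext}^1_\Lambda(\pi_*\Psi,\Lambda')$.

By induction the map is injective for $U(n)/U(l)$. It is then injective for every retract of this space, and the lemma follows. ∎

**Lemma 4.4.** *Let $W=U(n)/U(l)$. Then $\Phi W$ is dualizable. There are a $T(1)$-acyclic spectrum $D$ and a map $LD\to\Phi W$ which is onto on $\pi_*\mathcal E$. There are also a finite pointed $\Delta_2$-complex $K_0$ and a map $\Sigma^{-2}\Sigma^\infty(K_0)_{h\Delta_2}\to D$ which has an $E$-linear section after smashing with $E$.*

*Proof.* We use the unitary Weiss tower of $V\mapsto BU(V)$ (see [We], [A2]). Put $r=p^2$. The $r$-th layer has the form
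$$D(V)=(\Theta\wedge S^{\mathbb C^r\otimes V})_{hU(r)}$$
for a spectrum $\Theta$ with $U(r)$-action. The space $W$ is the fiber of $BU(l)\to BU(n)$. Let $D$ be the fiber of $D(\mathbb C^l)\to D(\mathbb C^n)$.

The fiber of $BU(V)\to BU(V\oplus\chi)$ is the odd sphere $X(V)=\Sigma S^{V\otimes\chi^{-1}}$. Its Weiss tower is its Goodwillie tower [A1]. So the relative tower for $W$ is built from Goodwillie towers of odd spheres by the fibrations (4.1). By induction, $\Phi W$ is computed by the $r$-th stage of this tower, whose top layer is $D$. The same induction, with Lemma 4.2(i), gives the first two assertions.

The $r$-th layer of $X(V)$ is $(\Theta\wedge S^{\mathbb C^r\otimes V}\wedge S(\mathbb C^r\otimes\chi)_+)_{hU(r)}$. Taking $\mathbb T$-orbits, we get a map
$$D_r(X(V))_{h\mathbb T}=(\Theta\wedge S^{\mathbb C^r\otimes V}\wedge\mathbb{CP}^{r-1}_+)_{hU(r)}\longrightarrow D(V).$$
By the projective bundle theorem it has a section after smashing with $E$, naturally in $V$. Moreover, $D_r(X(V))$ is naturally a retract of $\Sigma^{-2}(X(V)^{\wedge r})_{h\Delta_2}$.

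The stable fiber of $X(\mathbb C^l)^{\wedge r}\to X(\mathbb C^n)^{\wedge r}$ is
$$X(\mathbb C^l)^{\wedge r}\wedge S(\mathbb C^{n-l}\otimes\mathbb C[\Delta_2]\otimes\chi^{-1})_+.$$
The group $\mathbb T$ acts freely on it away from the base point, and we take $K_0$ to be the quotient. ∎

Write $h_*(P)=\pi_*(\mathcal E(P)\wedge\mathbb M)$. A map $f:\Sigma^sZ'_m\to D\wedge\mathbb M$ induces a homomorphism
$$f_\sharp:\ E^*(B\mathbb T)\to E^*(Z_m)\to h_*(D),$$
because $LZ'_m\simeq\mathbb S^{Z_m}$.

**Lemma 4.5.** *For $D$ as in Lemma 4.4, the images of the maps $f_\sharp$ span $h_*(D)$ over $\Lambda$.*

*Proof.* We first show that $h_*((K_0)_{h\Delta_2})$ is spanned by the images of maps from spaces $K\wedge BC_{p+}$ with $K$ finite.

The Artinian ring $E^0(B\Delta_2)\otimes\Lambda/p^a$ acts on this module. Consider the summand belonging to one local factor. The étale part of $G[p]$ has order $p$. So the characters with nilpotent Euler class on this factor form the annihilator of a subgroup $C'\subset\Delta_2$ of order at most $p$. The other Euler classes are invertible.

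Hence the summand is unchanged when $K_0$ is replaced by $K_0^{C'}$. By the Gysin sequences, for large $N$ it lies in the image of
$$\Big(K_0^{C'}\wedge\prod_iS(N\eta_i)_+\Big)_{h\Delta_2},$$
where the $\eta_i$ form a basis of the annihilator of $C'$. This space is $K\wedge BC'_+$ with $K$ finite. If $C'$ is trivial, it is a retract of $K\wedge BC_{p+}$.

It remains to span $h_*(K\wedge BC_{p+})\cong h_*(K)\otimes\mathcal O(G[p])$, where the norm identifies the homology and cohomology of $BC_p$. We use maps $g\wedge1$ with $g:\Sigma^s(\mathbb{CP}^m_+)^\vee\to K\wedge\mathbb M$. We may extend scalars to $\Lambda'$, after which $h_*(K)$ is spanned by $KU_*(K\wedge\mathbb M)$.

Pairing with the classes $\gamma^w$ identifies $KU_*(K\wedge\mathbb M\wedge\mathbb{CP}^\infty_+)$ with the locally constant functions $\kappa:\mathbb Z_p\to KU_*(K\wedge\mathbb M)$. The functions fixed by the Adams operations are those with $\kappa(rw)=\psi^r\kappa(w)$ for $r\in\mathbb Z_p^\times$. Every such function comes from $v_1$-periodic homotopy, by the fiber sequence defining the $K(1)$-local sphere. So after multiplication by a power of $v_1$, it is realized by a map $g$ for some $m$. For a given $w\in\{1,\ldots,p\}$, the value $\kappa(w)$ can be prescribed arbitrarily, by taking $\kappa$ supported on $w\mathbb Z_p^\times$.

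Let $\kappa$ have period $p^j$ with $j\ge1$. Then $(g\wedge1)_\sharp$ factors through $\mathcal O(G[p^j])$. It pulls functions back along the addition $\mu_{p^j}\times G[p]\to G[p^j]$, and then applies $\gamma^w\mapsto\kappa(w)$ to the first factor. A function $F$ of weight $w$ for translation by $\mu_{p^j}$ is therefore sent to $\kappa(w)\otimes F|_{G[p]}$.

The scheme $G[p^j]$ is a $\mu_{p^j}$-torsor over its étale quotient. Over the étale subgroup of order $p$, this torsor is induced from the $\mu_p$-torsor $G[p]$. So the functions of weight $w$ restrict onto all functions on $G[p]$ of weight $w$ mod $p$. Letting $w$ and $\kappa(w)$ vary, we obtain the whole module. ∎

*Proof of Theorem 1.3.* We may assume $e\ge1$. Take $a=\max\{e,2\}$ and put $Y=\Phi X\wedge\mathbb M$. Compose the map of Lemma 4.4 with the retraction to get $LD\to\Phi X$. By Lemmas 4.3 and 4.4, the image of $h_*(D)$ in $h_*(\Phi X)$ is not killed by $p^{e-1}$. By Lemma 4.5 there is a map $f:\Sigma^sZ'_m\to D\wedge\mathbb M$ such that the composite
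$$E^*(B\mathbb T)\xrightarrow{f_\sharp}h_*(D)\to h_*(\Phi X)\tag{4.2}$$
is not killed by $p^{e-1}$.

By duality, the induced map $\Sigma^s\mathbb S^{Z_m}\to Y$ is an element of $\pi_s(Y\otimes\mathbb S[Z_m])$. Let $z$ be its image in $\pi_s(Y\otimes\mathbb S[B\mathbb T])$. After inverting $u$, pairing with the Hurewicz image of $z$ gives (4.2). So $p^{e-1}z$ is nonzero in completed $E$-homology.

The completed $E$-homology of $Y$ is finitely generated. By Krull's intersection theorem, the Hurewicz image of $p^{e-1}z$ therefore stays nonzero when $Y$ is replaced by $Y/\alpha^b$ for some $b$. The spectrum $Y/\alpha^b$ is compact, since $\Phi X$ is dualizable. Theorem 1.5 now gives a $k$ such that $y=\tau_k(z)\in\pi_*(Y)$ satisfies
$$p^{e-1}y\notin\alpha^b\pi_*(Y).$$
On the other hand, $y$ is the image of $(Lf)_*(\tau_k|Z_m)$. By Lemma 3.3, $\alpha^cy=0$ for some $c$.

Regard $y$ as a map $\mathbb M\to\Phi X$, omitting suspensions from the notation. Let $V_b$ and $V_c$ be the cofibers of $\alpha^b$ and $\alpha^c$ on $\mathbb M$. Let
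$$V_b\xrightarrow{\ q\ }\mathbb M\xrightarrow{\ \iota\ }V_c$$
be the pinch map and the inclusion. The two properties of $y$ say that $p^{e-1}yq\ne0$, and that $y=\tilde y\iota$ for some $\tilde y:V_c\to\Phi X$.

By [HS] there are $v_2$-self maps $v'$ of $V_b$ and $v$ of $V_c$ with $v\iota q=\iota qv'$. Realize all these finite complexes, maps and homotopies by spaces. For large $N$, the class $\tilde yv^N$ is represented by an actual map $g_N$ from a suspension of $V_c$ to $X$. Then $g_N\iota q$ represents $yq\,v'^N\in v_2^{-1}\pi_*(X;V_b)$, which is not killed by $p^{e-1}$. Hence
$$p^{e-1}g_N\iota\ne0\quad\text{in }\pi_*(X;\mathbb Z/p^a).$$

These classes occur in arbitrarily high degrees, where the homotopy groups of $X$ are finite. Since $p$ is odd, the universal coefficient sequence splits. So infinitely many of the groups $\pi_i(X)$ have an element of order $p^e$. ∎

## 5. Proofs of Theorem 1.1 and Corollaries 1.2 and 1.4

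*Proof of Theorem 1.1.* We have $\mathrm{SU}(n)=U(n)/U(1)$. Restriction to $\Sigma\mathbb{CP}^{n-1}$ identifies $Q(\mathrm{SU}(n))$ with $TA/T^nA$, and $\theta$ with $\varphi$. Over $\mathbb Q_p$,
$$\varphi^{-1}(T)=(1+T)^{1/p}-1=\sum_{i\ge1}\binom{1/p}iT^i,\qquad\mathrm{ord}_p\binom{1/p}i=-i-\mathrm{ord}_p(i!).$$
So $T$ has order $p^{\,n-1+\mathrm{ord}_p((n-1)!)}$ in the cokernel of $\varphi$, and Theorem 1.3 applies. ∎

*Proof of Corollary 1.2.* Part (i) follows from Theorems 1.1 and 1.0(ii).

For part (ii), put $e=n-1+\mathrm{ord}_p((n-1)!)$, $c=\min\{e,e_p(n,k)\}$ and $\delta=e-c$. We must bound $\delta$ from below. By periodicity we may assume that $k\ge e$. The polynomial
$$P(x)=\sum_{m<n}m!\,S(k,m)\binom xm=\sum_{i=1}^{n-1}a_ix^i\in\mathbb Z[x]$$
satisfies $P(1)=1$ and $P(x)\equiv x^k\pmod{p^c}$ on $\mathbb Z_p$. In particular it vanishes mod $p^c$ on $p\mathbb Z_p$.

If a polynomial of degree less than $n$ vanishes mod $p^c$ on $\mathbb Z_p$, then its coefficients have order at least $c-\mathrm{ord}_p((n-1)!)=n-1-\delta$. Apply this to $P(rx)-r^kP(x)$, where $r$ topologically generates $\mathbb Z_p^\times$. We get
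$$\mathrm{ord}_p\big(a_i(r^i-r^k)\big)\ge n-1-\delta.\tag{5.1}$$

Suppose that $n=p+2$ and $\delta=0$. The same observation applied to $P(px)$ gives $p\mid a_i$ for $i\le p$, so $a_{p+1}$ is a unit. By (5.1), $r^k\equiv r^{p+1}\pmod{p^{p+1}}$. Hence for $1\le i\le p$, the order of $r^i-r^k$ is $1$ if $i=2$ and $0$ otherwise. By (5.1) again, $p^{p+2}\mid a_ip^i$ for these $i$. Then $\mathrm{ord}_pP(p)=p+1<c$, a contradiction. So $\bar e_p(p+2)<p+2=\exp_p(\mathrm{SU}(p+2))$.

Now let $n$ be large. We may assume $\delta\le n/4$. Put $\beta=\lfloor\log_pn\rfloor+1$. We have $\mathrm{ord}_p(r^i-r^{i'})\le\beta$ for $1\le i<i'<n$. So (5.1) gives $\mathrm{ord}_p(a_i)\ge n-1-\delta-\beta$ for all $i$ except at most one index $i_0$. Since $P(1)=1$, this index exists and $a_{i_0}$ is a unit. Since $p^c\mid P(p)$, we have $i_0\ge n/2$.

Write $P(p+p^2y)=\sum_hq_hy^h$, so that $q_h=p^h\sum_{i\ge h}a_ip^i\binom ih$. Put $d=\delta+2\beta+1\le i_0$. For $h\ge d$, the terms of the last sum with $i\ne i_0$ have order at least $n+\beta$. Also $\mathrm{ord}_p\binom{i_0}d<\beta$. Therefore
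$$\mathrm{ord}_p(q_h)\ge h+i_0\quad(h\ge d),\qquad\mathrm{ord}_p(q_d)<d+i_0+\beta.$$

Let $h\ge d$ be the largest index at which $\mathrm{ord}_p(q_h)$ is minimal among such indices. Then $h<d+\beta$. The $h$-th Mahler coefficient of $P(p+p^2y)$ is $h!\sum_{i\ge h}q_iS(i,h)$. It has order $\mathrm{ord}_p(h!\,q_h)$ and is divisible by $p^c$. Thus
$$e-\delta\le n+\frac p{p-1}(d+\beta).$$
Since $e=np/(p-1)-O(\log n)$, this gives $\delta\ge n/(2p-1)-O(\log n)$, uniformly in $k$. ∎

*Proof of Corollary 1.4.* The upper bounds are in [DT, Table 1]. That table also identifies a factor of each group which is a factor of a special unitary group or of a Stiefel manifold.

For $E_7$ at $p=5,7$, this is the factor of $\mathrm{SU}(18)$ containing $S^{35}$. The other factors of $\mathrm{SU}(18)$ are factors of $\mathrm{SU}(17)$, whose exponent is smaller by Corollary 1.2(i). So the factor in question has exponent $17+\mathrm{ord}_p(17!)$, which is $20$ or $19$.

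In the remaining cases the factor is an $S^{2m+1}$-bundle over $S^{2m+2p-1}$ with attaching map $\alpha_1$, where $m+p=12$, $18$ or $30$. The $e$-invariant of $\alpha_1$ has order $p$. So $Q$ has a basis $x,y$ with
$$\theta x=p^mx+\epsilon\,p^{m-1}y,\qquad\theta y=p^{m+p-1}y,$$
where $\epsilon$ is a unit. The class $x$ has order $p^{m+p}$ in $Q/\theta Q$, and Theorem 1.3 applies. ∎
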